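\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\hfill\rule{0.5em}{0.5em}\medskip}
\numberwithin{equation}{section}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\title{Quantization of the blow-up rates for parabolic equations with a gradient absorption term and a source}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the nonnegative solutions of the Chipot--Weissler equation
\[
u_t-\Delta u+|\nabla u|^q=u^p,\qquad \frac{2p}{p+1}<q<p,
\]
in $\mathbb{R}^N$, or in a ball with Dirichlet conditions. We determine \textit{all the blow-up rates} of the radially decreasing solutions, for any $N\geq1$ and $p>1$. If such a solution blows up at time $T$, then $(T-t)^{nq/(p-q)}\|u(.,t)\|_{L^\infty}$ has a positive finite limit for some \textit{integer} $n\geq1$. This integer is the number of intersections with a singular steady state which vanish at the origin at time $T$. We give the space-time profile, and we show that \textit{every} $n\geq1$ occurs.\bigskip

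\textbf{Keywords} Viscous Hamilton--Jacobi equation; gradient absorption; $L^\infty$ estimates; type II blow-up; zero number.\bigskip

\textbf{A.M.S. Subject Classification} 35K58, 35B44, 35B40, 35B45
\end{abstract}

\section{Introduction}

This article deals with the viscous Hamilton--Jacobi equation with a source,
\begin{equation}
u_t-\Delta u+|\nabla u|^q=u^p \label{eq}
\end{equation}
in $Q_{\Omega,T}=\Omega\times(0,T)$, where $p,q>1$, and $\Omega=\mathbb{R}^N$ or $\Omega$ is a ball $B_R$.\medskip

In the absence of the source, Bidaut-V\'eron and Dao \cite{BD} showed that the solutions with data in $L^s$ obey two $L^\infty$ estimates. One, of order $t^{-N/2s}$, comes from the diffusion. The other, of order $t^{-N/(sq+N(q-1))}$, comes from the gradient term alone. The first makes $\|u\|_{L^\infty}^{p-1}$ integrable in time when $s>N(p-1)/2$, the second when $s>N(p-q)/q$. So the gradient term is the stronger opponent of the source exactly when $q>2p/(p+1)$. On the other hand it does not prevent blow-up when $q<p$. We assume throughout that
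\begin{equation}
\frac{2p}{p+1}<q<p. \label{range}
\end{equation}
In this range a coefficient $\mu>0$ in front of $|\nabla u|^q$ can be removed by scaling.\medskip

The question is then to find the $L^\infty$ behaviour at the blow-up time. We answer it completely for the radially decreasing solutions. \textit{The possible rates are exactly}
\[
(T-t)^{-\frac{nq}{p-q}},\qquad n=1,2,3,\dots
\]
There is \textit{no restriction on $p$ or on the dimension}, and no assumption of monotonicity in time. The case of nonradial solutions is not treated.

\section{Main results}

\noindent We set $r=|x|$, and
\[
\sigma=\frac q{p-q},\qquad\theta=\frac{p(q-1)}{p-q},\qquad\kappa=\theta+1=(p-1)\sigma,\qquad K=\sigma^\theta,\qquad\omega=\frac1{\kappa qK}.
\]
The first inequality in (\ref{range}) means that $\theta>1$. All the solutions are nonnegative and classical. In case of a ball, they belong to $C^{2,1}(\overline{B_R}\times(0,T))$ and vanish on $\partial B_R$. A solution is called \textbf{radially decreasing} if it is radial, $u_r\leq0$ and $u_r\not\equiv0$.\medskip

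Equation (\ref{eq}) was introduced in \cite{CW}. We refer to \cite{So} and \cite{QS} for surveys and open problems, and recall what is known on its singularities.\medskip

$\bullet$ Large data blow up if $q<p$, see \cite{SW}. If $q\geq p$, decaying data do not, see \cite{STo}.

$\bullet$ If $q<2p/(p+1)$, the gradient term is a perturbation. For suitable subcritical $p$ the blow-up is of \textit{type I}, that means of order $(T-t)^{-1/(p-1)}$, see \cite{ST}, \cite{CFQ}, \cite{PQS}. If $q=2p/(p+1)$, self-similar solutions are constructed in \cite{STW}.

$\bullet$ In the range (\ref{range}), it is shown in \cite{CFQ} that the radially decreasing solutions in a ball blow up at one point, with $u\leq C|x|^{-\alpha}$ for any $\alpha>\sigma$. The exponent $\sigma$ is the one of the eikonal equation $|\nabla u|^q=u^p$, which also governs the stationary singularities, see \cite{BV}. We know of no published determination of the rate in this range.\bigskip

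In \textbf{Section \ref{tools}} we construct a decreasing steady state $U_*$ in a punctured ball, such that $U_*(r)\sim(\sigma/r)^\sigma$ as $r\to0$. We also prove a local estimate, valid for \textit{any} solution:

\begin{theorem}
\label{grad}Let $u$ be any solution of (\ref{eq}) in $B_{2a}\times(0,T)$, with no boundary condition, and $t_0\in(0,T)$. Then
\begin{equation}
|\nabla u|\leq C(1+u)^{p/q}\quad\text{in }B_a\times[t_0,T),\qquad C=C(N,p,q,a,t_0). \label{bern}
\end{equation}
If $u$ and $\nabla u$ are continuous up to $t=0$ and $|\nabla u|\leq C_0(1+u)^{p/q}$ at $t=0$, one can take $t_0=0$, with $C=C(N,p,q,a,C_0)$.
\end{theorem}

This is in the spirit of the estimate of \cite{SZ} for the equation without source. Other Bernstein estimates for (\ref{eq}) are given in \cite{LZ}, \cite{STo}.\bigskip

In \textbf{Sections \ref{outer} and \ref{class}} we prove our main result:

\begin{theorem}
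\label{main}Let $u$ be any radially decreasing solution in $Q_{\Omega,T}$, $T<\infty$, which is unbounded as $t\to T$. Then the origin is the only blow-up point, and there exist an integer $n\geq1$ and $A>0$ with the following properties.\medskip

(i) There holds
\begin{equation}
\lim_{t\to T}\,(T-t)^{\frac{nq}{p-q}}\|u(.,t)\|_{L^\infty(\Omega)}=(\sigma/A)^\sigma, \label{rate}
\end{equation}
\begin{equation}
u(x,t)\sim\Big(\frac{\sigma}{|x|+A(T-t)^n}\Big)^{\sigma}\qquad\text{as }(x,t)\to(0,T). \label{prof}
\end{equation}
More precisely $u=U_*(r+z)$ near $(0,T)$, where, for some $\varepsilon>0$,
\begin{equation}
z(r,t)=A\,(T-t-\omega r^\kappa)^n+O\big((T-t+r^\kappa)^{n+\varepsilon}\big). \label{fine}
\end{equation}

(ii) For any small $r_1>0$ and $t$ close to $T$, the function $u(.,t)-U_*$ has exactly $n$ zeros in $(0,r_1)$, and they tend to $0$ as $t\to T$.
\end{theorem}

Since $\sigma>1/(p-1)$, the blow-up is always of type II, while the final profile $(\sigma/|x|)^\sigma$ does not depend on the solution. By (\ref{prof}), $u(.,t)$ stays bounded in $L^s$ near the origin if and only if $s<N/\sigma=N(p-q)/q$. This is the exponent predicted by the regularizing effect of the gradient term. The integer $n$ is read on the critical norm:
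\[
\int_{B_{r_1}}u^{N/\sigma}(.,t)\,dx\sim n\,\sigma^N|S^{N-1}|\,|\ln(T-t)|.
\]

In \textbf{Section \ref{exis}} we show that the list cannot be shortened:

\begin{theorem}
\label{all}Let $\Omega=\mathbb{R}^N$ or any ball. For any integer $n\geq1$ there exists $u_0\in C_c^\infty(\Omega)$ whose solution is radially decreasing, blows up in finite time, and satisfies (\ref{rate}) with this $n$.
\end{theorem}

Discrete families of rates are known for $u_t-\Delta u=u^p$ above the Joseph--Lundgren exponent, hence for $N\geq11$, see \cite{HV}, \cite{Ma}, \cite{Mi}. They are also known for the boundary gradient blow-up of $u_t-u_{xx}=|u_x|^p$, see \cite{MS}. The idea of reading the rate on the vanishing intersections with a singular steady state comes from these works. There the rates are eigenvalues of a parabolic operator in self-similar variables. Here the limit operator is a \textit{transport} operator, which allows any rate and gives no compactness. The integer comes from the smoothness in time of $u$ away from the origin, which the gradient term carries down to the singularity.

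\section{Local estimates and singular steady state\label{tools}}

We denote by $C,c$ positive constants, and write $f\asymp g$ when $cg\leq f\leq Cg$.

\subsection{Estimate of the gradient}

Set $L=\partial_t-\Delta+q|\nabla u|^{q-2}\nabla u\cdot\nabla$. From Schauder estimates, $u_t$ and the components of $\nabla u$ are classical solutions of $L\psi=pu^{p-1}\psi$.\medskip

\begin{proof}[Proof of Theorem \ref{grad}]
Let $k=p/q$, $v=1+u$, $g=|\nabla u|$. Then $Lv\geq(q-1)g^q$, and $Lg\leq pv^{p-1}g$ where $g>0$. Fix $A_0$ such that $pA_0^{-q}<(q-1)/2$, and set
\[
\Psi=A_0v^k+\eta v,\qquad\eta=\Lambda\phi^{-q'},\qquad\phi=\frac{t-t_0/2}{1+t}\,(3a^2-|x|^2),\qquad q'=\frac q{q-1}.
\]
Then $\Psi\to\infty$ at the parabolic boundary of $\{t>t_0/2,\ |x|^2<3a^2\}$. At a first point where $g=\Psi$, there holds $L\Psi\leq Lg\leq pA_0^{-q}g^{q+1}/v$. Since $\partial_v\Psi\geq g/v$, we also have
\[
L\Psi\geq(q-1)g^{q+1}/v-k^2A_0v^{k-2}g^2-v|\eta_t-\Delta\eta|-(qvg^{q-1}+2g)|\nabla\eta|.
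\]
We divide by $g^{q+1}/v$, and use $g\geq v^k$, $g\geq\eta v\geq\eta$. This gives
\[
\frac{q-1}2\leq k^2A_0\,\eta^{2-q-q/p}+\eta^{-q-1}|\eta_t-\Delta\eta|+(q\eta^{-2}+2\eta^{-q})|\nabla\eta|.
\]
The first exponent is negative from (\ref{range}). Hence the right-hand side tends to $0$ uniformly as $\Lambda\to\infty$. Thus $g<\Psi$ for large $\Lambda$, and (\ref{bern}) follows. For the last assertion take $A_0\geq C_0$ and $\phi=3a^2-|x|^2$.
\end{proof}

\begin{corollary}
\label{hold}The function $V=(1+u)^{1-p}$ is H\"older continuous, locally in $x$, on $[t_0,T]$, with a bound independent of $u$. In the second case of Theorem \ref{grad} this holds on $[0,T]$.
\end{corollary}

\begin{proof}
Since $2p/q<p+1$, (\ref{bern}) shows that $V$, $\nabla V$ and $V_t-\Delta V$ are bounded.
\end{proof}

\subsection{Change of unknown}

For a radially decreasing solution we set
\[
w=\sigma u^{-1/\sigma},\qquad G=w_r=-u^{-p/q}u_r,\qquad h(t)=w(0,t).
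\]
Blow-up means that $w$ vanishes. The equation becomes
\begin{equation}
w_t=w_{rr}+\frac{N-1}rw_r+F(w,w_r),\qquad F(w,\xi)=Kw^{-\theta}(\xi^q-1)-(\sigma+1)\frac{\xi^2}w. \label{w}
\end{equation}
From Theorem \ref{grad} and Corollary \ref{hold}, locally in $\Omega$ and where $w$ is bounded, $G$ is bounded and $w$ is H\"older continuous up to $t=T$. The linearized operator is $\mathcal{M}=\mathcal{M}_0-d$, where $\mathcal{M}_0=\partial_t-\partial_r^2-b\partial_r$ and
\[
b=\frac{N-1}r+qKw^{-\theta}G^{q-1}-2(\sigma+1)\frac Gw,\qquad d=\theta Kw^{-\kappa}(1-G^q)+(\sigma+1)\frac{G^2}{w^2}.
\]
There holds
\begin{equation}
\mathcal{M}w_t=0,\qquad\mathcal{M}G+\frac{N-1}{r^2}G=0,\qquad\mathcal{M}_0w=-Kw^{-\theta}(1+(q-1)G^q)+(\sigma+1)\frac{G^2}w. \label{lin}
\end{equation}
We often use the following remark: if $y'+ay=f$ on $[r/2,r]$, with $a\geq a_0>0$, then
\begin{equation}
|y(r)|\leq e^{-a_0r/2}|y(r/2)|+a_0^{-1}\sup|f|. \label{ode}
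\end{equation}
For $f$ smooth on an interval $(0,r_0)$, we define its \textbf{order}
\[
\ord f=\sup\{s:\ f^{(i)}(r)=O(r^{s-i})\text{ as }r\to0,\text{ for all }i\geq0\}.
\]

\begin{lemma}
\label{stat}Equation (\ref{w}) has a smooth increasing stationary solution $w_*$ on an interval $(0,r_*]$, such that $w_*(0)=0$ and $\ord(w_*'-1)\geq\theta-1$. We set $U_*=(\sigma/w_*)^\sigma$.
\end{lemma}

\begin{proof}
Solve the stationary equation for $r\geq r_j$, with $w(r_j)=r_j$, $G(r_j)=1$, and $r_j\to0$. Let $\Lambda r_*^{\theta-1}\leq1/2$. As long as $|G-1|\leq\Lambda r^{\theta-1}$, we have $r/2\leq w\leq2r$. At a point where $G-1=\pm\Lambda r^{\theta-1}$, the equation gives $\pm G'\leq(C-c\Lambda)/r$, with $C,c$ independent of $\Lambda$. This is negative for large $\Lambda$, so the bound persists up to $r_*$. A subsequence converges to a solution $w_*$, and $w_*''=O(1/r)$.

Let $l\geq3$ and assume $w_*^{(i)}=O(r^{1-i})$ for $i<l$. By differentiation, $y=w_*^{(l)}$ is bounded by a power of $1/r$, and $y'+by=O(r^{1-l-\theta})$, with $b\asymp r^{-\theta}$. Then $y=O(r^{1-l})$ from (\ref{ode}). Finally the equation shows that $w_*^{-\theta}((w_*')^q-1)$ has order at least $-1$.
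\end{proof}

Where $w<w_*(r_*)$, we define $\rho$ and $z$ by
\[
w=w_*(\rho),\qquad z=\rho-r.
\]
Then $u=U_*(r+z)$, and $z$ has the sign of $U_*-u$. As long as $u$ is bounded, $z(0,t)>0$ and $z_r(0,t)=-1$. Subtracting the equations of $w$ and $w_*$, we find a \textit{linear} equation:
\begin{equation}
\mathcal{P}z=0,\qquad\mathcal{P}=\partial_t-\partial_r^2-\tilde b\,\partial_r-\tilde d,\qquad\tilde b=\frac{N-1}r+B,\qquad\tilde d=\frac{N-1}{r\rho}, \label{z}
\end{equation}
\[
B=\frac{w_*''(\rho)}{w_*'(\rho)}(\rho_r+1)+\int_0^1F_\xi\big(w,w_*'(\rho)(1+sz_r)\big)\,ds.
\]
Since $\theta>1$, for any $C_1>0$ there holds
\begin{equation}
B\asymp\rho^{-\theta}\qquad\text{if }0\leq\rho_r\leq C_1\text{ and }\rho\text{ is small}. \label{B}
\end{equation}

\subsection{Zero number}

We use two classical facts on the solutions of $\psi_t=\psi_{rr}+b\psi_r+d\psi$ on an interval, when at each end $\psi$ either does not vanish or vanishes identically.\medskip

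(Z$_1$) If the coefficients are bounded, the number of sign changes of $\psi(.,t)$ is nonincreasing. This follows from the maximum principle, and also holds for moving ends and for radial solutions in a ball.

(Z$_2$) (Angenent \cite{An}) If moreover $b_r,b_t$ are bounded, then after the initial time the number of zeros is finite and nonincreasing, and it drops at each multiple zero. In particular all the zeros are simple, except at isolated times.\medskip

Both apply to $z$ on $(0,r_1)$ as long as $u$ is bounded and $z(r_1,t)\neq0$, because $z>0$ near the axis.

\section{Estimates near the blow-up point\label{outer}}

In Sections \ref{outer} and \ref{class}, $u$ is as in Theorem \ref{main}, and $\tau=T-t$. Then $h(T)=0$. From the strong maximum principle and the Hopf lemma, $G>0$ for $r>0$, and $w_{rr}(0,t)>0$, for $t<T$ close to $T$.

\subsection{Lower bound of the slope}

The second step below is a variant of the method of Friedman and McLeod \cite{FM}, which was used for (\ref{eq}) in \cite{CFQ}.

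\begin{lemma}
\label{fm}The origin is the only blow-up point. Near $(0,T)$,
\begin{equation}
G\geq c_0\min(1,rw^{-\kappa/2}),\qquad w\geq cr. \label{low}
\end{equation}
\end{lemma}

\begin{proof}
(i) Suppose $w(r_1,T)=0$ for some $r_1>0$. Then $w\to0$ uniformly on $I=[r_1/2,r_1]$ as $t\to T$. Let $\phi$ be smooth on $I$, equal to $-1$ at the ends and to $1$ at the middle, and $\chi=w+\phi$. Where $G<\varepsilon\chi$, with $\varepsilon$ small, we have $d\geq0$, and from (\ref{lin}), for $t\geq t_1$ close to $T$,
\[
\Big(\mathcal{M}+\frac{N-1}{r^2}\Big)\chi\leq-Kw^{-\theta}+C(w^{-1}+\varepsilon^{q-1}w^{-\theta})<0.
\]
For small $\varepsilon$, $G\geq\varepsilon\chi$ on the parabolic boundary of $I\times(t_1,T)$, hence inside. Then $w(r_1,t)\geq\varepsilon\int_I\phi^+$, a contradiction.\medskip

(ii) Choose $r_0,t_0$ such that $w\leq1$ on $[0,r_0]\times[t_0,T)$. Set
\[
y=\varepsilon rw^{-\kappa/2},\qquad\ell=(1+y^2)^{-1},\qquad\Phi=\varepsilon y\,\ell^{1/2}.
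\]
Then $\mathcal{M}_0\Phi/\Phi=\ell\,\mathcal{M}_0\ln y+(2\ell-3\ell^2)(\partial_r\ln y)^2$, and from (\ref{lin}),
\[
\frac1\Phi\Big(\mathcal{M}+\frac{N-1}{r^2}\Big)\Phi\leq Kw^{-\kappa}\Big(\frac\kappa2-\theta+CG^q\Big)+\frac{(1-\ell)(N-1+3\ell)}{r^2}+C\Big(\frac G{rw}+\frac{G^2}{w^2}\Big).
\]
Where $G<\Phi$, we have $G\leq\varepsilon\min(1,y)$. Since $1-\ell\leq y^2$ and $\kappa>2$, the last two terms are then at most $C\varepsilon^2w^{-\kappa}$. As $\kappa/2<\theta$, the right-hand side is negative for small $\varepsilon$.

From (i) and the strong maximum principle, $G(r_0,t)\geq c$ on $[t_0,T)$. Also $G(r,t_0)\geq cr$. So $G\geq\Phi$ on the parabolic boundary for small $\varepsilon$, hence inside. This is the first inequality. If $w(r,t)\leq r$ with $r$ small, then $G\geq c_0$ on $[r/2,r]$, and the second one follows.
\end{proof}

In particular $w$ is smooth for $r>0$ up to $t=T$, and the sets $\{w<\epsilon\}$ form a basis of neighbourhoods of $(0,T)$.

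\subsection{A maximum principle without inner boundary condition}

We say that an estimate holds \textbf{in the outer region} if, for any $\gamma\in(1,\kappa/2)$, it holds in
\[
\mathcal{O}_\gamma=\{r>w^\gamma\}
\]
near $(0,T)$, with constants depending on $\gamma$. In the outer region,
\begin{equation}
c_0\leq G\leq C,\qquad r\leq Cw,\qquad w^\theta/r\leq w^{(\theta-1)/2},\qquad b\asymp w^{-\theta},\qquad|w_t-w_{rr}|\leq Cw^{-\theta}. \label{out}
\end{equation}
The values of $w(.,t)$ on $[r/2,r]$ are comparable. Moreover \textit{each derivative of $w$ is bounded by a power of $1/w$}. Indeed $w$ is H\"older continuous, so (\ref{out}) persists on backward cylinders whose size is a power of $w$, and interior estimates apply there.

The drift $b$ carries information towards the origin. For this reason a rough bound on the inner boundary is enough:

\begin{lemma}
\label{mp}Let $\mathcal{Q}=\partial_t-\partial_r^2-b_1\partial_r-d_1$. Assume that in the outer region $b_1\asymp w^{-\theta}$, $d_1\leq Cw^{-\theta}/r$, and, for some $J>0$,
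\[
|\psi|\leq w^{-J},\qquad E\geq w^J,\qquad\mathcal{Q}E\geq c|\mathcal{Q}\psi|+w^J.
\]
Then $|\psi|\leq CE$ in the outer region. The same holds in its intersection with $\{r<\tau^\mu\}$, $\mu>0$, provided $|\psi|\leq CE$ on $\{r=\tau^\mu\}$.
\end{lemma}

\begin{proof}
Let $\gamma<\gamma_1<\gamma_2<\kappa/2$, and $\Theta=(w^{\gamma_1}/r)^I$ with $I$ large. Then $\Theta\geq w^{-J}$ on $\{r=w^{\gamma_2}\}$, and $\Theta\leq w^J$ in $\mathcal{O}_\gamma$. From (\ref{out}), in $\mathcal{O}_{\gamma_2}$,
\[
\mathcal{Q}\Theta/\Theta\geq(cI-C)w^{-\theta}/r-CIw^{-\kappa}-CI^2r^{-2}.
\]
This is positive if $r\leq\delta w$, for a small fixed $\delta$ and $w$ small. If $r\geq\delta w$, then $\Theta\leq C_Iw^{I(\gamma_1-1)}$. So $\mathcal{Q}\Theta\geq-w^J/2$ in $\mathcal{O}_{\gamma_2}\cap\{w<\epsilon\}$, for small $\epsilon$. For large $\Lambda$, the function $\Psi=\Lambda(E+\Theta)$ satisfies $\mathcal{Q}\Psi>|\mathcal{Q}\psi|$ in this set, and $\Psi\geq|\psi|$ on its boundary for $t<T$. Hence $|\psi|\leq\Psi$, and $\Psi\leq2\Lambda E$ in $\mathcal{O}_\gamma$.
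\end{proof}

\subsection{Estimates of all the derivatives}

We write $\partial^\alpha=\partial_r^i\partial_t^j$ and $|\alpha|=i+j$.

\begin{proposition}
\label{symb}In the outer region, $rw_{rr}\to0$ at $(0,T)$, and
\begin{equation}
|\partial^\alpha w|\leq C_\alpha r^{1-|\alpha|},\qquad\text{for any }|\alpha|\geq1. \label{sy}
\end{equation}
Moreover $w\leq C(r+\tau)$ near $(0,T)$.
\end{proposition}

\begin{proof}
\textbf{First step: the first derivatives.} For $s=\theta-\beta$, with $\beta>0$ small, (\ref{lin}) gives
\[
\mathcal{M}w^{-s}=Kw^{-s-\kappa}\big(s(1+(q-1)G^q)-\theta(1-G^q)+O(w^{\theta-1})\big)\geq cw^{-s-\kappa},
\]
because $G\geq c_0$. Then $|w_t|\leq Cw^{\beta-\theta}$ from Lemma \ref{mp}. Taking $\beta\leq\min(1,(\theta-1)/2)$, we can write (\ref{w}) as
\[
G_r+Kw^{-\theta}(G^q-1)=O(w^{\beta-\theta}).
\]
Since $(G^q-1)/(G-1)\geq1$, (\ref{ode}) and (\ref{out}) imply $|G-1|\leq Cw^\beta$. Hence $|d|\leq Cw^{\beta-\kappa}$, and $\mathcal{M}(2-w^{\beta/2})\geq cw^{\beta/2-\kappa}$. A second use of Lemma \ref{mp} gives $|w_t|\leq C$.

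Let $r=\tau$ be small. We start from $w(r,T)\leq Cr$ and integrate $w_t$ backward in time. By continuity the segment stays in the outer region, and $w(\tau,t)\leq C\tau$. Since $0\leq G\leq C$, it follows that $w\leq C(r+\tau)$.\medskip

\textbf{Second step: $w_{rr}$.} As $w_r$ and $w_t$ are bounded, we can apply the interior estimates to $\mathcal{M}w_t=0$ in cylinders of radius $w^\theta$. They give $|w_{rt}|\leq Cw^{-\theta}$. From (\ref{lin}), $y=w_{rr}$ satisfies
\[
y_r+by=w_{rt}-dG+(N-1)G/r^2.
\]
Then $r|w_{rr}|\leq C(w+w^\beta+w^\theta/r)\leq Cw^\beta$, from (\ref{ode}). Since $b$ is decreasing in $w$ for fixed $G$ and small $w$, we deduce
\begin{equation}
b_r\leq o(w^{-\theta}/r),\qquad d=o(w^{-\theta}/r). \label{sg}
\end{equation}

\textbf{Third step: induction.} We order the derivatives by $|\alpha|$, and then by $j$. Let $\psi=\partial^\alpha w$, with $|\alpha|\geq2$ and $\psi\neq w_{rr}$, and assume (\ref{sy}) for the previous derivatives. The function $\mathcal{F}(r,w,\xi)=(N-1)\xi/r+F(w,\xi)$ satisfies
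\[
|\partial_r^{l_1}\partial_w^{l_2}\partial_\xi^{l_3}\mathcal{F}|\leq Cw^{-\theta}r^{-l_1-l_2}.
\]
Apply $\partial^\alpha$ to (\ref{w}). In the chain rule, the only terms containing a derivative not yet estimated are $b\psi_r$, $d\psi$ and $ib_r\psi$. Thus
\[
(\mathcal{M}-ib_r)\psi=O(w^{-\theta}r^{-|\alpha|}).
\]
From (\ref{sg}), $(\mathcal{M}-ib_r)r^{1-|\alpha|}\geq cw^{-\theta}r^{-|\alpha|}$. Lemma \ref{mp} gives (\ref{sy}).
\end{proof}

By Lemma \ref{stat}, $\rho$ satisfies the same estimates as $w$. Hence, in the outer region,
\begin{equation}
\tilde b\asymp w^{-\theta},\quad\tilde b_r\leq o(w^{-\theta}/r),\quad|\partial^\alpha\tilde b|\leq C_\alpha w^{-\theta}r^{-|\alpha|},\quad|\partial^\alpha\tilde d|\leq C_\alpha r^{-2-|\alpha|}. \label{coef}
\end{equation}
At $t=T$ we have $w\asymp r$, and $z_r=(z_t-z_{rr}-\tilde dz)/\tilde b$ has order at least $\theta-1$. Therefore
\begin{equation}
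\ord\big(\tilde b(.,T)-qKr^{-\theta}\big)\geq-1. \label{b0}
\end{equation}

\section{Classification of the rates\label{class}}

\subsection{Expansions at the blow-up time}

We call $\psi$ \textbf{tame} if there is $s_0$, \textit{independent of $\alpha$}, such that $|\partial^\alpha\psi|\leq C_\alpha r^{-s_0-|\alpha|}$ in the outer region. For example $z$ is tame. For such a function we set $\psi^{[l]}(r)=\partial_t^l\psi(r,T)$, and define its \textbf{weight}
\[
\wt\psi=\inf_{l\geq0}\big(\ord\psi^{[l]}+\kappa l\big)\in\mathbb{R}\cup\{\infty\}.
\]
Since $\ord\psi^{[l]}+\kappa l\geq\theta l-s_0$, a finite infimum is attained, and only at finitely many $l$. The weight of a product is at least the sum of the weights. We introduce
\[
\mathcal{T}=\partial_t-qKr^{-\theta}\partial_r,\qquad X=t-T+\omega r^\kappa,
\]
so that $\mathcal{T}X=0$ and $\wt X^n=\kappa n$. From (\ref{coef}) and (\ref{b0}), $\wt(\tilde b-qKr^{-\theta})\geq-1$ and $\wt\tilde d\geq-2$. Thus
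\begin{equation}
\wt(\mathcal{P}\psi-\mathcal{T}\psi)\geq\wt\psi-2. \label{gain}
\end{equation}
The next lemma is the origin of the quantization.

\begin{lemma}
\label{quant}Let $\psi$ be tame, with $\wt\psi<\kappa+\wt\mathcal{P}\psi$. Then $\wt\psi=\kappa n$ for an integer $n\geq0$, and there is $a\neq0$ such that $\wt(\psi-aX^n)>\kappa n$.
\end{lemma}

\begin{proof}
Let $\nu=\wt\psi$. As $\kappa>2$, (\ref{gain}) gives $\wt\mathcal{T}\psi>\nu-\kappa$. Let $n$ be the last index at which the infimum $\nu$ is attained. Both $\psi^{[n+1]}$ and
\[
(\mathcal{T}\psi)^{[n]}=\psi^{[n+1]}-qKr^{-\theta}(\psi^{[n]})'
\]
have order greater than $\nu-\kappa(n+1)$. Hence $\ord(\psi^{[n]})'>\ord\psi^{[n]}-1$. By integration, $\psi^{[n]}$ is the sum of a constant $n!\,a$ and of a function of order greater than $\ord\psi^{[n]}$. This forces $a\neq0$ and $\ord\psi^{[n]}=0$, so $\nu=\kappa n$.

The function $\phi=\psi-aX^n$ satisfies $\wt\phi\geq\kappa n$ and $\mathcal{T}\phi=\mathcal{T}\psi$. If $\wt\phi=\kappa n$, the same argument gives $\ord\phi^{[n]}=0$, which is false.
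\end{proof}

It remains to exclude $\wt z=\infty$. To this end we construct exact solutions of each weight. From (\ref{low}) and (\ref{B}), we can choose $r_0,t_0$ such that, in
\[
\mathcal{D}=\{h(t)^{\kappa/2}<r<r_0,\ t_0<t<T\},
\]
there holds $r\geq cw^{\kappa/2}$, $\tilde b\asymp w^{-\theta}$ and $\mathcal{P}r^{-2}\geq cr^{-3}$. Near $(0,T)$, $\mathcal{D}$ contains the outer region, and $z>0$ for $r\leq h^{\kappa/2}$.

\begin{lemma}
\label{germ}For any integer $j\geq0$ there is a tame solution $\psi_j$ of $\mathcal{P}\psi_j=0$ in $\mathcal{D}$ near $(0,T)$, which vanishes for $r=h^{\kappa/2}$, and such that $\wt(\psi_j-X^j)>\kappa j$.
\end{lemma}

\begin{proof}
Assume that $\psi_0,\dots,\psi_{j-1}$ are constructed. Let $\chi$ be smooth, $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. For $\lambda\in\ell^\infty$ set $\phi_\lambda(r)=\sum_{m\geq0}\lambda_m\chi(2^mr)$. Let $e_\lambda$ solve
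\[
\mathcal{P}e_\lambda=\phi_\lambda\mathcal{P}X^j\ \text{ in }\mathcal{D},\qquad e_\lambda=\phi_\lambda X^j\ \text{ on its parabolic boundary}.
\]
We have $|\mathcal{P}X^j|\leq Cr^{-2}$ and $|\phi_\lambda|\leq C\|\lambda\|(1+|\ln r|)$. By comparison,
\begin{equation}
|e_\lambda|\leq C\|\lambda\|r^{-2}. \label{el}
\end{equation}
The function $e_\lambda$ is tame. Indeed its derivatives are bounded by powers of $1/w$, from the interior estimates. Suppose $|\partial^{\alpha'}e_\lambda|\leq Cr^{-2-|\alpha'|}$ for the indices before $\alpha$, in the order used for Proposition \ref{symb}. Then (\ref{coef}) gives $(\mathcal{P}-i\tilde b_r)\partial^\alpha e_\lambda=O(w^{-\theta}r^{-3-|\alpha|})$, and Lemma \ref{mp} applies with $E=r^{-2-|\alpha|}$.

From (\ref{gain}), $\kappa+\wt\mathcal{P}e_\lambda>\kappa j$. Applying Lemma \ref{quant} repeatedly, we find numbers $a_0(\lambda),\dots,a_j(\lambda)$ such that
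\[
\wt\Big(e_\lambda-\sum_{l<j}a_l\psi_l-a_jX^j\Big)>\kappa j.
\]
They are given by
\[
a_l(\lambda)=\lim_{r\to0}\,(\omega r^\kappa)^{-l}\Big(e_\lambda-\sum_{l'<l}a_{l'}\psi_{l'}\Big)(r,T).
\]
From (\ref{el}) and the Banach--Steinhaus theorem, they are successively bounded linear forms on $\ell^\infty$. So the values of $a_j$ at the unit vectors $\delta_m$ are summable, and $a_j(\delta_m)\neq1$ for some $m$. For $\lambda=\delta_m$ we have $\phi_\lambda=1$ near $0$, and we take
\[
\psi_j=(1-a_j)^{-1}\Big(X^j-e_\lambda+\sum_{l<j}a_l\psi_l\Big).
\]
\end{proof}

\subsection{Vanishing intersections}

The function $z(.,T)$ does not vanish identically on any interval. Otherwise $u_t(.,T)$ would vanish there, which is excluded by Lemma \ref{nondeg} in the Appendix. So there are arbitrarily small $r_1$ with $z(r_1,T)\neq0$. From (Z$_2$), for $t$ close to $T$, $z(.,t)$ has a constant finite number of zeros in $(0,r_1)$, all simple. This number is nondecreasing in $r_1$, so it takes a constant value $Z$ for small $r_1$.

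\begin{lemma}
\label{fin}There holds $\wt z\leq\kappa Z$.
\end{lemma}

\begin{proof}
Suppose $\wt z>\kappa Z$, so that $z(r,T)=o(r^{\kappa Z})$. Take $r_1$ as above and $t_1$ close to $T$, such that $\psi_0,\dots,\psi_Z$ are defined in $\mathcal{D}\cap\{r\leq r_1,\,t\geq t_1\}$, and $z(r_1,.)\neq0$ on $[t_1,T]$. Recall that $\psi_j(r,T)\sim(\omega r^\kappa)^j$. Choose $\varepsilon_Z$ of sign opposite to $z(r_1,T)$, and then $\varepsilon_{Z-1},\dots,\varepsilon_0$ of alternating signs, each one small enough with respect to the previous ones. Each new term creates a sign change closer to $0$. Thus
\[
\hat z=z+\sum_{j\leq Z}\varepsilon_j\psi_j
\]
has at least $Z+1$ sign changes in $(0,r_1)$ at time $T$, hence also at times close to $T$.

The $\varepsilon_j$ can be taken arbitrarily small. Then $\hat z(.,t_1)$ has exactly $Z$ zeros, and $\hat z$ does not vanish for $r=r_1$. Also $\hat z=z>0$ for $r=h^{\kappa/2}$. This contradicts (Z$_1$).
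\end{proof}

\subsection{Proof of Theorem \ref{main}}

From Lemmas \ref{fin} and \ref{quant}, there exist $n\leq Z$, $a\neq0$ and $\varepsilon>0$ such that $\psi=z-aX^n$ has weight greater than $\kappa n+\varepsilon$. We have $n\geq1$, because $z(0,T)=0$. Set $A=(-1)^na$.\medskip

\textbf{First step: away from the axis.} Let $1/\kappa<\mu<1/2$ and $r\geq\tau^\mu$. Since $w\leq C(r+\tau)$, the segment from $(r,t)$ to $(r,T)$ lies in the outer region. As $\psi$ is tame, Taylor's formula in $t$ gives
\[
\partial_r^i\psi=\sum_{l<l_0}(\psi^{[l]})^{(i)}(r)\frac{(-\tau)^l}{l!}+O\big(r^{-s_0-i}(\tau/r)^{l_0}\big).
\]
Here $\tau/r\leq r$, so the remainder is $O(r^{\kappa n+\varepsilon-i})$ for a large fixed $l_0$. The $l$-th term is $O(r^{s-i}(\tau/r^\kappa)^l)$ with $s>\kappa n+\varepsilon$, and $\tau/r^\kappa\leq r^{1/\mu-\kappa}$. Fixing $\mu$ close enough to $1/\kappa$, we get
\begin{equation}
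|\partial_r^i(z-aX^n)|\leq C_ir^{\kappa n+\varepsilon-i}\qquad\text{for }r\geq\tau^\mu. \label{ext}
\end{equation}

\textbf{Second step: near the axis.} Let $r\leq\tau^\mu$, so that $w\leq C\tau^\mu$. For small $\beta>0$ set
\[
\phi=z-A\tau^n,\qquad E=\tau^n(2\tau^{\mu\beta}-r^\beta)\asymp\tau^{n+\mu\beta}.
\]
Since $\mu\kappa>1$, (\ref{ext}) gives $|\phi|\leq CE$ for $r=\tau^\mu$. In the outer region,
\[
|\mathcal{P}\phi|\leq C\tau^n(\tau^{-1}+r^{-2}),\qquad\mathcal{P}E\geq\tau^n\big(cr^{\beta-1}w^{-\theta}-C\tau^{-1}-Cr^{-2}\big).
\]
Take $\beta$ so small that $\mu(\kappa-\beta)>1$ and $(1+\beta)\kappa/2<\theta$. Then $\tau^{-1}+r^{-2}=o(r^{\beta-1}w^{-\theta})$. From Lemma \ref{mp},
\begin{equation}
z=A\tau^n+O(\tau^{n+\mu\beta})\qquad\text{in }\mathcal{O}_\gamma\cap\{r\leq\tau^\mu\}. \label{int}
\end{equation}
Fix $\gamma$. The points outside $\mathcal{O}_\gamma$ satisfy $w\leq h+Cw^\gamma$, hence $r\leq(2h)^\gamma$. Thus the point $r=(3h)^\gamma$ lies in $\mathcal{O}_\gamma$, and also in $\{r<\tau^\mu\}$ because $h\leq C\tau$. On $[0,(3h)^\gamma]$ we have $z=z(0,t)+O(h^\gamma)$, with $z(0,t)\sim h$. Therefore $h\sim A\tau^n$, so that $A>0$. Moreover (\ref{int}) extends to all $r\leq\tau^\mu$, with a possibly smaller $\beta$.

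With (\ref{ext}), this proves (\ref{fine}), for a smaller $\varepsilon$. Then $r+z\sim r+A\tau^n$, and (\ref{prof}) and (\ref{rate}) follow.\medskip

\textbf{Third step: the zeros.} From (\ref{ext}), $(r^{-\theta}\partial_r)^nz=a\,n!\,(qK)^{-n}+O(r^\varepsilon)$ for $r\geq\tau^\mu$. By Rolle's theorem, $z(.,t)$ has at most $n$ zeros in $[\tau^\mu,r_1]$. It has none in $[0,\tau^\mu]$, from the second step. Thus $Z\leq n$, and $Z=n$. The zeros tend to $0$, because $z(r,T)\neq0$ for small $r>0$.\hfill\rule{0.5em}{0.5em}

\section{Existence of all the rates\label{exis}}

We look for a solution whose first $n$ nodal intervals disappear at the same time. The main point is to show that a small nodal interval cannot survive near the axis, however singular the solution is there.

\subsection{A sweeping lemma}

\begin{lemma}
\label{sweep}There is $\bar r>0$ with the following property. Let $r_1\leq\bar r$, $\delta,c_1>0$ and $s=\pm1$. Then there is $\varepsilon_0>0$ such that, for any bounded radially decreasing solution on $\overline{B_{r_1}}\times[t_1,t_1+\delta]$ with $\rho<r_*$, the conditions
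\[
sz(.,t_1)\geq-\varepsilon_0\ \text{ on }[0,r_1],\qquad sz(r_1,.)\geq c_1\ \text{ on }[t_1,t_1+\delta]
\]
imply $sz(.,t_1+\delta)>0$ on $[0,r_1]$.
\end{lemma}

\begin{proof}
We can assume $t_1=0$. Let $\mathcal{P}_0=\mathcal{P}+\tilde d$, and fix $\beta\in(0,1)$ with $(1-\beta)(\theta-1)\geq2\beta$. Set
\[
\varphi=\varepsilon_1t^{-1/2}e^{-(2-r)^2/4t},\qquad\phi=\frac2\beta\,\varepsilon^{1-\beta}\big(2-(r+\varepsilon)^\beta\big).
\]
In the case $N=1$, $s=1$, take instead $\phi=\varepsilon$. We choose $\varepsilon_1$ such that $\varphi<\min(c_1,\bar r/2)$ and $0<\varphi_r\leq1$. Then we choose $\varepsilon$ such that $\phi<\varphi(0,\delta)$, and $\varepsilon_0<\min\phi$. It is enough to prove that $y=sz+\phi-\varphi$ remains positive.

Consider a first zero of $y$. It does not occur for $t=0$ or $r=r_1$. It does not occur for $r=0$ either, because $y_r(0,t)\leq-s+\phi'(0)<0$. So it is an interior point, where $y_r=0$ and $\mathcal{P}_0y\leq0$. There $0\leq\rho_r\leq4$ and $\rho\leq2\bar r$, so (\ref{B}) holds if $\bar r$ is small. Since $\varphi_t=\varphi_{rr}$, we have $\mathcal{P}_0\varphi<0$. We reach a contradiction if we show that
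\begin{equation}
\mathcal{P}_0\phi+\tilde d\,sz\geq0. \label{cl}
\end{equation}
This is clear if $N=1$, $s=1$. In the other cases,
\[
\mathcal{P}_0\phi=|\phi'|\Big(B+\frac{N-1}r-\frac{1-\beta}{r+\varepsilon}\Big),\qquad|\phi'|=2\Big(\frac\varepsilon{r+\varepsilon}\Big)^{1-\beta}.
\]
If $s=1$ and $z\geq0$, then (\ref{cl}) holds because $N\geq2$. Otherwise $z\leq\phi$, so $\rho\leq C(r+\varepsilon)^{1-\beta}$. Setting $Y=(r+\varepsilon)^{-\beta}/\rho$, we get
\[
B\geq c(r+\varepsilon)^{-\beta}Y,\qquad(r+\varepsilon)^{-1}\leq CY.
\]
If $r\geq\varepsilon$, then $\tilde d\,sz\geq-\tilde d\phi\geq-C|\phi'|Y$. If $r\leq\varepsilon$, then $|\phi'|\geq1$, and
\[
\tilde d|z|=(N-1)\Big|\frac1r-\frac1\rho\Big|\leq|\phi'|\Big(\frac{N-1}r+CY\Big).
\]
In both cases (\ref{cl}) follows, for $\bar r$ and $\varepsilon$ small.
\end{proof}

\subsection{A simplex of initial data}

Fix $n\geq1$, and $r_0\leq\bar r$ such that $4r_0<r_*$ and $B_{4r_0}\subset\Omega$. Let $0=a_0<a_1<\dots<a_n<r_0$ and $a_{n+1}=2r_0$. For $0\leq i\leq n$, let $\chi_i$ be smooth on $[0,\infty)$, positive on $(a_i,a_{i+1})$, zero outside $[a_i,a_{i+1}]$, with maximum $1$. We take $\chi_0=1$ near $0$, and $\chi_n(r_0)=1$. Let
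\[
\Sigma=\Big\{\lambda=(\lambda_0,\dots,\lambda_{n-1}):\ \lambda_i>0,\ \sum\lambda_i=1\Big\}.
\]
For $\lambda\in\Sigma$ and $0<\eta\leq\eta_0$, we set $u_0=U_*(\rho_0)$ on $B_{3r_0}$, where
\[
\rho_0=\sqrt{r^2+\eta^2\lambda_0^2\chi_0^2}+\eta\sum_{0<i<n}(-1)^i\lambda_i\chi_i+(-1)^n\eta_0\chi_n.
\]
Here $\eta_0$ is fixed so small that $0\leq\rho_0'\leq2$. We extend $u_0$ as a nonincreasing function in $C_c^\infty(\Omega)$, in a way independent of $\eta,\lambda$. The corresponding solution is radially decreasing, and it exists as long as it is bounded, see \cite{QS}. By comparison it depends continuously on $\lambda$ in $L^\infty$, before its blow-up time.

From Corollary \ref{hold}, there is $t_\sharp>0$ such that, up to the minimum of $t_\sharp$ and the blow-up time, the functions $z$ are well defined near $[0,r_0]$, have a \textit{common modulus of continuity}, and satisfy $(-1)^nz(r_0,t)\geq\eta_0/2$. From (Z$_1$), $z(.,t)$ has at most $n$ sign changes on $[0,r_0]$. Let $t^*=t^*(\eta,\lambda)>0$ be the supremum of the times in this interval at which it has exactly $n$.

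For $t<t^*$ and $z(r,t)\neq0$, call \textit{index} of $(r,t)$ the number of sign changes of $z(.,t)$ on $[0,r]$. The numbers of sign changes on $[0,r]$ and on $[r,r_0]$ are lower semicontinuous, with sum $n$. So the index is locally constant in $(r,t,\lambda)$. Let $m_i(t)$ be the maximum of $|z(.,t)|$ over the points of index $i$. Then $m_i(t)$ is continuous in $\lambda$, and has the same modulus of continuity in $t$ as $z$. Moreover $m_n\geq\eta_0/2$, and $m_i(0)=\eta\lambda_i$ for $i<n$.

\begin{lemma}
\label{die}Consider a sequence of parameters $(\eta_j,\lambda^j)$ and of times $t_j<t_j^*$, such that $\min_im_i(t_j)\to0$. Then $t_j^*-t_j\to0$.
\end{lemma}

\begin{proof}
Suppose $t^*_j>t_j+\delta$ along a subsequence. We can assume that $z_j(r,t_j+t)$ converges uniformly on $[0,r_0]\times[0,\delta]$ to a function $z$, and that each $m_i(t_j)$ converges. Let $i_0$ be the first index with a positive limit. There is $r_1>0$ such that $z(r_1,0)\neq0$ and $(r_1,t_j)$ has index $i_0$ for large $j$, up to a further extraction. Decreasing $\delta$, we get $(-1)^{i_0}z_j(r_1,.)\geq c_1>0$ on $[t_j,t_j+\delta]$. So the index at $r_1$ remains $i_0$.

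If $i_0\geq1$, then $(-1)^{i_0}z_j(.,t_j)\geq-o(1)$ on $[0,r_1]$. From Lemma \ref{sweep}, $z_j(.,t_j+\delta)$ has no sign change on $[0,r_1]$. This is a contradiction.

If $i_0=0$, then $z_j(r_1,.)>0$, so the solutions are uniformly bounded near $[r_1,r_0]$. From Theorem \ref{grad} and parabolic regularity, the convergence holds there in $C^{2,1}$ for $t>0$. Since some $m_i(t_j)$ tends to $0$, $z(.,0)$ has less than $n$ sign changes on $[r_1,r_0]$. From (Z$_1$) and (Z$_2$), there is $t\in(0,\delta)$ at which $z$ has less than $n$ zeros there, all simple. The same is true of $z_j(.,t_j+t)$ for large $j$. This contradicts $i_0=0$.
\end{proof}

\subsection{Proof of Theorem \ref{all}}

From Lemma \ref{die} with $t_j=0$, we can fix $\eta$ so small that $t^*<t_\sharp$ for all $\lambda\in\Sigma$. We define
\[
M(\lambda)=\lim_{t\to t^*}\big(m_0(t),\dots,m_{n-1}(t)\big)\in[0,\infty)^n.
\]

\textit{Some component of $M(\lambda)$ vanishes.} If the solution blows up at $t^*$, then the first zero of $z$ tends to $0$ by Theorem \ref{main}, so $M_0=0$. If it does not, and all the $M_i$ are positive, then the $n$ sign changes persist after $t^*$, which is impossible.\medskip

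\textit{The map $M$ is continuous.} Let $\lambda^j\to\lambda\in\Sigma$. For any $t<t^*(\lambda)$, we have $t<t^*(\lambda^j)$ for large $j$, and the $m_i(t)$ converge. By a diagonal argument there are times $t_j\to t^*(\lambda)$ to which Lemma \ref{die} applies. Thus $t^*(\lambda^j)\to t^*(\lambda)$. Then $M(\lambda^j)\to M(\lambda)$, from the common modulus of continuity.\medskip

\textit{The map $M$ vanishes at some point.} This is already proved if $n=1$. Let $n\geq2$. As $\lambda$ approaches $\partial\Sigma$, Lemma \ref{die} with $t_j=0$ gives $t^*\to0$, hence $M(\lambda)-\eta\lambda\to0$. So $M$ extends continuously to $\overline\Sigma$, with $M(\lambda)=\eta\lambda$ on $\partial\Sigma$. If $M$ had no zero, $M/\sum M_i$ would be a retraction of $\overline\Sigma$ onto $\partial\Sigma$. This contradicts Brouwer's theorem.\medskip

Let $M(\lambda)=0$. Since $z(0,t)\leq m_0(t)\to0$, the solution blows up at $T=t^*$. Let $r(t)$ be the last sign change of $z(.,t)$. Then $z(.,T)=0$ on $[0,\limsup_{t\to T}r(t)]$. From (\ref{fine}), $r(t)\to0$. So exactly $n$ intersections vanish at the origin, and Theorem \ref{main} gives (\ref{rate}) with this $n$.\hfill\rule{0.5em}{0.5em}

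\section{Appendix}

In the proof of Theorem \ref{main}, the boundary condition, or the fact that $\Omega=\mathbb{R}^N$, is used only in the next lemma. We recall two results on the functions satisfying $|\psi_t-\Delta\psi|\leq C(|\psi|+|\nabla\psi|)$ in $D\times(t_0,t_1]$, where $D$ is a domain.\medskip

$\bullet$ If $\psi(.,t_1)$ vanishes on an open subset of $D$, then it vanishes in $D$, see \cite{Fe}.

$\bullet$ If $D$ is the exterior of a ball, $\psi$ is bounded and $\psi(.,t_1)=0$, then $\psi\equiv0$, see \cite{ESS}.

\begin{lemma}
\label{nondeg}Let $u$ be as in Theorem \ref{main}. Then $u_t(.,T)$ does not vanish identically on any interval.
\end{lemma}

\begin{proof}
Suppose $u_t(.,T)=0$ on an interval $I$ away from $0$ and $\partial\Omega$. Recall that $Lu_t=pu^{p-1}u_t$.\medskip

(i) Case $\Omega=\mathbb{R}^N$. From Lemma \ref{fm} and Theorem \ref{grad}, $u$, $\nabla u$ and $u_t$ are bounded away from the origin, for $t\in[t_0,T]$. By the first result above, $u_t(x,T)=0$ for $x\neq0$. By the second one, $u_t=0$ for $|x|>1$ and $t>t_0$. By the first one again, $u_t\equiv0$ for $t>t_0$. This contradicts the blow-up.\medskip

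(ii) Case $\Omega=B_R$. Near $\partial\Omega$, $u$ is bounded and $u_t-\Delta u\leq C$, so $u_r(R,t)$ is bounded. From the maximum principle for $u_r$, estimate (\ref{bern}) holds in $\Omega\times[t_0,T)$. Since $2p/q-2<p-1$, it follows that $e^{\Lambda t}(1+u)^{2p}$ is a supersolution of $L\psi=pu^{p-1}\psi$ for large $\Lambda$.

The set of times where $u_t(0,t)\neq0$ is open and accumulates at $T$. From (Z$_1$) and (Z$_2$), there are times $t_1$ arbitrarily close to $T$ at which $u_t(.,t_1)$ has at most $Z_0$ zeros in $[0,R)$, all simple, with $Z_0$ independent of $t_1$. Let $\varphi\in C_c^\infty(I)$ have $Z_0+1$ sign changes. Let $\psi$ solve $L\psi=pu^{p-1}\psi$ with Dirichlet conditions and $\psi(.,t_1)=\varphi$. Then $|\psi|\leq C(1+u)^{2p}$, uniformly in $t_1$. Hence $\psi(.,T)\to\varphi$ uniformly on $I$ as $t_1\to T$. We fix $t_1$ such that $\psi(.,T)$ has at least $Z_0+1$ sign changes in $I$.

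For small $\varepsilon>0$, the solution $u_t+\varepsilon\psi$ has at most $Z_0$ sign changes at time $t_1$, and at least $Z_0+1$ at times close to $T$. This contradicts (Z$_1$).
\end{proof}

\end{document}
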